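\documentclass[11pt,leqno]{amsart}
\usepackage[letterpaper,margin=1.08in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2.3em,label=\textnormal{(\alph*)}}

\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\RZ}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Complete Intersections in Mixed Characteristic]{Rationality and Kov\'acs Vanishing for Complete Intersections in Mixed Characteristic}
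\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a flat local complete intersection over a mixed characteristic discrete valuation ring is Du Bois if its special fiber is semi-log canonical. If in addition the generic fiber is klt, then the total space has rational singularities and satisfies Grauert--Riemenschneider vanishing. There is no restriction on the dimension, the residue characteristic, or the ramification. We deduce Kov\'acs vanishing for plt families, the vanishing theorem of Steenbrink and Kov\'acs for log canonical ones, and a bound on the coherent cohomology of every regular model. The proof moves cohomology classes along a projective family of jets whose Euler characteristic is prime to $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Over the complex numbers, two theorems govern the cohomology of the singularities of the minimal model program. Klt singularities are rational \cite{Elk}, and log canonical singularities are Du Bois \cite{KK}. The second leads to Kov\'acs vanishing \cite{Kov}, which comes in two forms. Let $\pi\colon Y\to X$ be a log resolution. If $X$ and $Z\subset X$ are Du Bois and $\pi$ is an isomorphism away from $Z$, then $R^i\pi_*\cO_Y(-E)=0$ for $i>0$, where $E=\pi^{-1}(Z)_{\rm red}$. For a log canonical pair, the same holds with $E$ replaced by the sum $B_\pi$ of the divisors of discrepancy $-1$.

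In mixed characteristic much less is known. Regular schemes have rational singularities by Chatzistamatiou and R\"ulling \cite{CR}. Klt threefolds with perfect residue fields of characteristic $p>5$ are rational \cite{HW,ABL,BK}. Ajit and Bhutani \cite{AB} proved Kov\'acs vanishing for excellent log canonical threefolds when $p$ is large. These threefold results depend on the minimal model program and on vanishing theorems for surfaces. In arbitrary dimension there are results in the extreme degrees: $R^1\pi_*\omega_Y=0$ for Cohen--Macaulay schemes of klt type \cite{BKR}, and $R^{\dim X-1}\pi_*\cO_Y(-E)=0$ for schemes of lc type, with $E$ the exceptional divisor \cite{Kaw}. The complex proofs cannot be imitated, since in characteristic $p$ relative Kawamata--Viehweg vanishing fails already over a regular fourfold \cite{IY}.

We treat all degrees, all dimensions and all primes for families of complete intersections. Let $R$ be an excellent discrete valuation ring with uniformizer $\varpi$, fraction field $K$ of characteristic zero, and perfect residue field $k$ of characteristic $p>0$. By a \emph{locally stable lci} we mean a normal integral scheme $X$, flat, separated and of finite type over $R$, which is a local complete intersection and whose special fiber $X_k$ is semi-log canonical (slc). By adjunction, the last condition holds whenever $(X,X_k)$ is log canonical.

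The main theorem is as follows.

\begin{theorem}[cf.\ \cite{Elk,Sch,AB}]\label{thm:main}
Let $X$ be a locally stable lci such that $X_K$ is klt. Then for every resolution $\pi\colon Y\to X$,
\[
R\pi_*\cO_Y\simeq\cO_X\qquad\text{and}\qquad R\pi_*\omega_Y\simeq\omega_X .
\]
If $(X,X_k)$ is plt and $\pi$ is a log resolution of this pair, then also $R^i\pi_*\cO_Y(-B_\pi)=0$ for all $i>0$.
\end{theorem}

Without the klt hypothesis we obtain the Du Bois property, in the form given by Schwede \cite{Sch}, together with the first form of Kov\'acs vanishing.

\begin{theorem}[cf.\ \cite{KK} and {\cite[Theorem 6.1]{Kov}}]\label{thm:DB}
Let $X$ be a locally stable lci. The following hold in a neighborhood of $X_k$.
\begin{enumerate}
\item Suppose that $X$ is closed in an open subscheme $P\subseteq\A^n_R$. If $\rho\colon\widetilde P\to P$ is a resolution and $D=\rho^{-1}(X)_{\rm red}$ is an SNC divisor, then $R\rho_*\cO_D\simeq\cO_X$.
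\item Let $Z\subsetneq X$ be a closed subscheme of one of the following kinds:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item an slc lci subscheme of $X_k$, such as a closed point or $X_k$ itself;
\item an $R$-flat lci subscheme with slc special fiber, such as a section;
\item the union of $X_k$ and a subscheme as in \textnormal{(ii)}.
\end{enumerate}
Let $\pi\colon Y\to X$ be a resolution which is an isomorphism over $X\setminus Z$, and such that $E=\pi^{-1}(Z)_{\rm red}$ is an SNC divisor. Then $R^i\pi_*\cO_Y(-E)=0$ for all $i>0$.
\end{enumerate}
\end{theorem}

No resolutions in mixed characteristic are needed beyond those named in the statements. As a result, we can also control regular models which do not dominate $X$.

\begin{theorem}[cf.\ \cite{CR,Ama}]\label{thm:models}
Assume that $k$ is algebraically closed. Let $X$ be a proper locally stable lci with $X_K$ klt, and let $Y$ be any regular proper $R$-scheme birational to $X$. Then $H^i(Y,\cO_Y)$ is a quotient of $H^i(X,\cO_X)$ for every $i$. In particular, if $X$ is a complete intersection in $\PP^n_R$, then $H^i(Y,\cO_Y)=0$ for $0<i<\dim X_K$.
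\end{theorem}

The lci hypothesis cannot be dropped from Theorem~\ref{thm:main}; see \S\ref{sec:example}. Our results stop short of the full complex picture in two ways. We prove the vanishing for $B_\pi$ only in the plt case. We also say nothing about log canonical complete intersections whose special fiber is not slc.

Here is the idea of the proof. We work on the space of valuations of the ambient affine space, with sheaves defined by bounds on absolute values. Through each point near $X$ we pass a disc on which the equations of $X$ are almost constant, but which moves away from the singular locus. A maximum principle on the disc then improves the bound satisfied by a cohomology class. We cannot choose a single disc coherently, so we use a projective family of discs and average by the trace of a perfect complex. This requires an Euler characteristic prime to $p$. We find one by reducing a Hilbert series modulo $p$ and showing that it has a pole.

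The use of jets for complete intersections goes back to Musta\c t\u a \cite{Mus} and Ein--Musta\c t\u a \cite{EM}. Using Euler characteristics in place of degrees of points is an idea of Esnault--Levine--Wittenberg \cite{ELW}, and the count of equations is modeled on Tsen's theorem. Lemma~\ref{lem:disc} is a weighted variant of van der Put's acyclicity results for bounded functions on discs \cite{vdP}.

\section{Preliminaries}
From here until \S\ref{sec:proofs}, the field $k$ is algebraically closed, and $R$ is either a discrete valuation ring as above or the field $k$ itself. The second case is needed for the special fiber in Theorem~\ref{thm:main}. Statements involving $\varpi$ or $K$ refer to the first case only.

\subsection{Conventions and resolutions}
A \emph{resolution} is a proper birational morphism from a regular integral scheme. We follow \cite{Kol} for singularities of pairs. All that we use about an slc scheme is that it is reduced and that its normalization, with the conductor as boundary, is log canonical. We write $K(S)$ for the function field of $S$.

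The letter $P$ denotes an affine open subscheme of $\A^n_R$. A \emph{complete intersection} in $P$ is a closed subscheme $X$ with ideal $I=(f_1,\dots,f_c)$, where $c\ge1$, the $f_j$ are polynomials over $R$, and the nonempty fibers of $X$ have dimension $d=n-c$. Every flat lci over $R$ is locally of this form. A statement about $\cO(P)$-modules holds \emph{at $x$} if it holds after localizing at $x$. It holds \emph{along $P_k$} if it holds at every closed point of $P_k$.

\subsection{Valuations and weights}
Let $S$ be an integral, quasi-compact and separated scheme. Its Riemann--Zariski space $\RZ S$ is the set of valuation rings of $K(S)$ with a center on $S$. It is the inverse limit of the blow-ups of $S$ in nonzero ideals of finite type, which we call \emph{models}; see \cite{Tem}. It is a spectral space, and the stalks of its structure sheaf $\cO$ are the valuation rings. We write valuations multiplicatively, and put $\RZ A=\RZ{\Spec A}$.

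A \emph{weight} on $S$ is a function $\mu$ on $\RZ S$ which is locally of the form $|h|^t$, with $h\in K(S)^\times$ and $t\in\Q$. Products, maxima and minima of finitely many weights are weights. For a finite set $\mathfrak a\subset K(S)$ with a nonzero element, or for the ideal it generates, put $|\mathfrak a|=\max_{h\in\mathfrak a}|h|$. A weight is \emph{tame} if it is a finite product of weights $|\mathfrak a|^t$ with $t\in\Z_{(p)}$. Define subsheaves of the constant sheaf $K(S)$ by
\[
\cO(\mu)=\{h: |h|\le\mu\},\qquad \fr(\mu)=\bigcup_{t>0}\cO(\mu^t)\quad\text{for }\mu\le1 .
\]
The direct image of $\cO(\mu)$ on each model is quasi-coherent, and $H^i(\RZ S,\cO(\mu))$ is the colimit of the cohomology groups of these direct images \cite[Tag 0A37]{Stacks}. In particular, cohomology commutes with localization on $S$. It also commutes with filtered unions of sheaves.

For a closed subset $Z\subsetneq S$ with ideal $I_Z$, put $\fr_Z=\fr(|I_Z|)$. Its stalk at a valuation ring $V$ is the radical of $I_ZV$. Since the ideals of $V$ are totally ordered,
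\begin{equation}\label{eq:lattice}
\fr_{Z\cup Z'}=\fr_Z\cap\fr_{Z'},\qquad \fr_{Z\cap Z'}=\fr_Z+\fr_{Z'}.
\end{equation}

Cohomology classes pull back along dominant morphisms. We also need to restrict them to an integral closed subscheme $X'\subsetneq P$. A regular system of parameters at the generic point of $X'$ defines a valuation ring $W\subset K(P)$ with residue field $K(X')$. Taking preimages in $W$ gives a map of ringed spaces
\[
\iota\colon\RZ{X'}\longrightarrow\RZ P .
\]
If $I$ vanishes on $X'$ and $g\in\cO(P)$ does not, then $\iota^{-1}\cO\to\cO$ kills $\fr(\min(1,|I|/|g|))$.

\subsection{Main tools}
We use three trace maps.

\begin{lemma}\label{lem:trace}
All schemes below are integral, separated and of finite type over $R$.
\begin{enumerate}
\item Let $S_1\to S$ be finite and surjective, of degree prime to $p$. Then the pullback $H^i(\RZ S,\cO(\mu))\to H^i(\RZ{S_1},\cO(\mu))$ has a retraction, compatible with inequalities between weights.
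\item Let $S_1\to S$ be projective and surjective. Assume that $\chi(\cO_T)$ is prime to $p$ for every model $T$ of the generic fiber. Let $\mu'\le\mu$ be weights on $S$, both locally of the form $|h|$. If the pullback of $\alpha\in H^i(\RZ S,\cO(\mu))$ comes from $H^i(\RZ{S_1},\cO(\mu'))$, then $\alpha$ comes from $H^i(\RZ S,\cO(\mu'))$.
\item Let $Y$ be regular, let $(Y,\Delta)$ be klt, and let $\mu$ be the weight equal to $|h|^{-t}$ wherever $\Delta=t\operatorname{div}h$. For every line bundle $\mathcal L$ on $Y$, the map $H^i(Y,\mathcal L)\to H^i(\RZ Y,\mathcal L\otimes\cO(\mu))$ has a retraction.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By flattening \cite{RG}, the normalizations in $K(S_1)$ of the models of $S$ are cofinal among the models of $S_1$. Use the field trace divided by the degree.

(b) The sheaves, the classes and the relation between them are defined on a morphism of models $f\colon S_1'\to S'$. By \cite{RG} we may assume that $f$ is flat. Then $Rf_*\cO$ is a perfect complex. Multiplication followed by the trace gives
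\[
Rf_*\cO\longrightarrow R\mathcal End(Rf_*\cO)\longrightarrow\cO_{S'} .
\]
Its composite with $\cO_{S'}\to Rf_*\cO$ is the Euler characteristic of the generic fiber, which is a unit. Now tensor with the line bundles $\cO(\mu')\subseteq\cO(\mu)$.

(c) On a normal model $\sigma\colon Y'\to Y$, the direct image of $\cO(\mu)$ is $\cO_{Y'}(\lfloor\sigma^*\Delta\rfloor)$. Since the pair is klt, this lies in $\cO_{Y'}(K_{Y'/Y})$, the lowest cohomology sheaf of $\sigma^!\cO_Y$. The Grothendieck traces $R\sigma_*\sigma^!\cO_Y\to\cO_Y$ give compatible retractions.
\end{proof}

Part (c) applies if $\Delta$ has multiplicity less than one at every point, and also if $\Delta$ is SNC with coefficients less than one \cite[2.10, 2.11]{Kol}. Take $\Delta=tE$ and $\mathcal L=\cO_Y(-E)$ for an SNC divisor $E$, and let $t$ tend to $1$. We get an injection
\begin{equation}\label{eq:snc}
H^i(Y,\cO_Y(-E))\hookrightarrow H^i(\RZ Y,\fr_E).
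\end{equation}

The singularities enter only through the dimensions of the jet schemes $J_eX$. Let $X$ be a complete intersection of dimension $d$ over a field, and let $g$ be a polynomial. Consider the following conditions.
\begin{itemize}
\item[(L)] $\dim J_eX\le(e+1)d$ for all $e\ge0$.
\item[(J)] There is $\varepsilon>0$ such that $\dim\{\gamma\in J_eX:\ord_\gamma g\ge l\}\le(e+1)d-\varepsilon l$ for all $e\geq 0$ and $0\le l\le e+1$.
\end{itemize}
Both are unchanged by field extension. If (J) holds for $g$, it holds for every power of $g$.

\begin{proposition}[\cite{IR}]\label{prop:jets}
Let $X\subset P$ be a complete intersection over a perfect field.
\begin{enumerate}
\item If $X$ is slc, then \textnormal{(L)} holds.
\item If $X$ is klt and has a resolution, then \textnormal{(J)} holds for every $g$ which vanishes on no component of $X$.
\end{enumerate}
\end{proposition}
\begin{proof}
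Pass to the algebraic closure. In (a) put $g=1$ and $\varepsilon=l=0$. In (b), $X$ is Gorenstein and hence canonical. Choose $\varepsilon>0$ such that $\varepsilon\operatorname{div}g$ has multiplicity less than one everywhere on the resolution. Then $(X,\varepsilon\operatorname{div}g)$ is log canonical.

On a reduced lci the image of $\Omega^d_X\to\omega_X$ is the Jacobian ideal times $\omega_X$. So its Mather--Jacobian discrepancies are the usual discrepancies of the normalization with its conductor. Inversion of adjunction \cite[Theorem 3.23]{IR} holds in every characteristic. It says that the Mather--Jacobian minimal log discrepancy of $(X,g^\varepsilon)$ along a nowhere dense closed subset equals the minimal log discrepancy of $(P,I^cg^\varepsilon)$ there. Hence $(P,I^cg^\varepsilon)$ is log canonical along $X$.

By \cite[\S3]{IR}, each component of $\{\ord I\ge e+1,\ \ord g\ge l\}$ in the arc space of $P$ defines a divisorial valuation $q\ord_F$, and its codimension is $q$ times the log discrepancy of $F$ over $P$. This is at least $c(e+1)+\varepsilon l$.
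\end{proof}

\section{Discs and jets}
\subsection{A maximum principle}
Let $V$ be a valuation ring with fraction field $L$, and extend its valuation to $\overline L$. Fix $r\in|\overline L^\times|$. The Gauss valuation of $L(s)$ is given by $\|\sum a_js^j\|=\max_j|a_j|r^j$. Let $\mathbb D=\{a\in\overline L:|a|<r\}$ and
\[
A=\{h\in L(s): h\text{ has no pole in }\mathbb D\text{ and }\|h\|\le1\}.
\]
This is the localization of $\{h\in L[s]:\|h\|\le1\}$ at the ideal $\{|h(0)|<1\}$. A finite set $\fb\subset L[s]$ has \emph{order at most $N$} if $\|\fb\|=\max_{b\in\fb}\|b\|$ is nonzero and is attained by a term $a_js^j$ with $j\le N$.

\begin{lemma}\label{lem:disc}
Suppose that $\fb$ has order at most $N$. Let $\theta\ge0$ be rational with $\theta N<1$, let $\kappa\in|\overline L^\times|$, and put $\nu=\kappa\,(\|\fb\|/|\fb|)^\theta$. Then
\[
H^j(\RZ A,\cO(\nu))=0\quad\text{for }j>0,
\]
and every global section $h$ of $\cO(\nu)$ is regular at $s=0$, with $|h(0)|\le\kappa$. For $r=1$ and $\nu=1$, the vanishing also holds when $\mathbb D$ is replaced by the closed disc $\{|a|\le1\}$.
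\end{lemma}
\begin{proof}
The fibers of a model of $\Spec A$ have dimension at most one, since $L(s)/L$ has transcendence degree one. So quasi-coherent sheaves on models have no cohomology in degrees $j\ge2$ \cite[Tag 0E7D]{Stacks}. Only $j\le 1$ needs an argument.

\emph{Step 1: $L$ is algebraically closed and $\nu=1$.} Rescale so that $r=1$. By the stable modification theorem \cite{Tem}, every model of $\PP^1_V$ is dominated by a nodal curve $\rho\colon C\to\PP^1_V$. Its fibers are trees of rational curves. So $H^1(C,\rho^*\cO(m))=0$ for $m\ge0$, by cohomology and base change. The colimit over $m$ gives $H^1(\rho^{-1}\A^1_V,\cO)=0$. Since $A$ is a localization of $V[s]$, we get $H^1(\RZ A,\cO)=0$ for both kinds of disc.

\emph{Step 2: $L$ is algebraically closed.} Rescale so that $r=\kappa=\|\fb\|=1$. For $a\in\mathbb D$, write $\|\cdot\|_{a,\lambda}$ for the Gauss valuation with center $a$ and radius $\lambda\le1$. Put $G_a(\lambda)=\|\fb\|_{a,\lambda}^{-\theta}$. The order of $\fb$ is unchanged by translation by $a$. So $\|\fb\|_{a,\lambda}$ is a maximum of monomials in $\lambda$ of degree at most $N$. Hence $G_a$ is piecewise monomial, with exponents in $(-1,0]$.

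For $0\ne t\in V$, consider the weight
\[
\nu_{a,t}=G_a(|t|)\,\frac{|t|}{\max(|s-a|,|t|)} .
\]
With $\lambda=\max(|s-a|,|t|)$ we have $\nu\ge G_a(\lambda)\ge G_a(|t|)|t|/\lambda=\nu_{a,t}$. The sheaf $\cO(\nu_{a,t})$ is isomorphic to the inverse of the ideal $(s-a,t)\cO$, so there is a Koszul sequence
\[
0\longrightarrow\cO(\nu_{a,t})\longrightarrow\cO^{\oplus2}\longrightarrow(s-a,t)\cO\longrightarrow0 .
\]
The ideal $(s-a,t)A$ is integrally closed, because $A/(s-a)=V$. So the sequence is exact on global sections, and Step 1 gives $H^1(\cO(\nu_{a,t}))=0$.

We claim that the subsheaves $\cO(\nu_{a,t})$ generate $\cO(\nu)$. It is enough to check this at a valuation $w$ dominating $A$, since the other stalks are localizations of these. Let $h\ne0$ satisfy $|h|_w\le\nu(w)$. Among $0$ and the zeros and poles of $h$ and of the nonzero elements of $\fb$, choose $a$ minimizing $\lambda=|s-a|_w$. Then $a\in\mathbb D$, and $|s-a'|_w=\max(\lambda,|a-a'|)$ for each of these points $a'$. Thus
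\[
\nu(w)=G_a(\lambda)\quad\text{and}\quad|h|_w=H(\lambda),\qquad\text{where }H(\lambda')=\|h\|_{a,\lambda'} .
\]
The function $H$ is piecewise monomial with integer exponents. The break points of $H$ and $G_a$, and the crossing points of their monomial pieces, lie in the divisible group $|L^\times|$. So $\lambda$ lies in an interval $[\lambda_1,\lambda_2]$ with end points in $|V|$ on which both functions are monomial and $H\le G_a$.

If the exponent of $H$ on this interval is nonnegative, take $|t|=\lambda_2$. Then
\[
\nu_{a,t}(w)=G_a(\lambda_2)\ge H(\lambda_2)\ge H(\lambda).
\]
Otherwise the exponent is at most $-1$, hence smaller than that of $G_a$. The inequality $H\le G_a$ then bounds $\lambda$ from below by a crossing point, so we may take $\lambda_1>0$. With $|t|=\lambda_1$ we get
\[
\nu_{a,t}(w)=G_a(\lambda_1)\lambda_1/\lambda\ge H(\lambda_1)\lambda_1/\lambda\ge H(\lambda).
\]
This proves the claim.

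A finite sum of the subsheaves $\cO(\nu_{a,t})$ is invertible, so it is the quotient of their direct sum by a vector bundle. That bundle is defined on a model and has no $H^2$. Therefore $H^1(\cO(\nu))=0$. The claim also shows that $\cO(\nu)\subseteq L\cdot\cO$.

\emph{Step 3: the general case.} We may assume that $V$ is henselian. Indeed, passing to the henselization is a faithfully flat, ind-\'etale base change on $A$. The local rings of an \'etale algebra over a valuation ring are valuation rings, and the value groups do not grow. So the formation of $\RZ A$ and $\cO(\nu)$ commutes with this base change, and so does cohomology.

Let $\overline A$ be the ring defined like $A$ over $\overline L$. It is integral over $A$, so $\RZ{\overline A}\to\RZ A$ is surjective. Step 2 now gives $\cO(\nu)\subseteq L\cdot\cO$. The ring $LA$ is a principal ideal domain, so $R\Gamma(\RZ A,L\cdot\cO)=LA$. A global section $h$ of $\cO(\nu)$ thus has no pole in $\mathbb D$. It satisfies $\|h\|\le\kappa$, since the Gauss valuation is a point of $\RZ A$. Hence $|h(0)|\le\kappa$.

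It remains to show that every section $\xi$ of $L\cO/\cO(\nu)$ comes from $LA$. By Steps 1 and 2, its pullback is represented by some $\overline h\in\overline L\,\overline A$. At the Gauss valuation, $\xi$ is represented by some $h_1\in L(s)$. So $\|h_1-\overline h\|\le\kappa$.

Let $\operatorname{pp}(h)$ be the sum of the principal parts of $h$ at its poles in $\mathbb D$. Rescale to $r=1$ over $\overline L$ and divide by the monic polynomial defining these poles. This shows that $\|\operatorname{pp}(h)\|\le\|h\|$. Hence
\[
\|\operatorname{pp}(h_1)\|=\|\operatorname{pp}(h_1-\overline h)\|\le\kappa .
\]
Since $V$ is henselian, $\mathbb D$ is Galois stable, so $\operatorname{pp}(h_1)\in L(s)$. Thus $h=h_1-\operatorname{pp}(h_1)$ lies in $LA$. The function $h-\overline h$ has no pole in $\mathbb D$ and has Gauss norm at most $\kappa\le\nu$. So it is a global section of $\cO(\nu)$ on $\RZ{\overline A}$, and $h$ represents $\xi$.
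\end{proof}

\begin{corollary}\label{cor:affine}
We have $H^i(\RZ P,\cO)=0$ for $i>0$.
\end{corollary}
\begin{proof}
Consider $q\colon\RZ{S\times\A^1}\to\varprojlim(S'\times\A^1)$, where $S'$ runs over the models of $S$. Each local ring of the target is a localization of the ring $A$ of a closed unit disc. So $Rq_*\cO=\cO$ by Lemma~\ref{lem:disc}, and $H^i(\RZ{S\times\A^1},\cO)=H^i(\RZ S,\cO)[s]$. Since $\RZ R=\Spec R$, induction gives the result for $\A^n_R$. Now localize.
\end{proof}

Next we let the disc vary. Let $S$ be integral, separated and of finite type over $R$, with a dominant morphism $x_0\colon S\to P$ and a weight $r$. A \emph{family of discs of radius $r$} is a polynomial
\[
x(s)=x_0+x_1s+\dots+x_es^e,\qquad x_j\in K(S)^n,\quad |x_j|r^j\le1 .
\]
For $v\in\RZ S$, let $A_v$ be the ring of the open disc of radius $r(v)$. Then $x(s)$ defines a dominant morphism $\Spec A_v\to P$.

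\begin{proposition}\label{prop:transport}
Let $\mu$ be a weight on $P$, let $\kappa$ be a weight on $S$, and let $\fb\subset K(S)[s]$ be finite. Let $\theta\ge0$ be rational with $\theta N<1$. Suppose that for every $v\in\RZ S$ the set $\fb$ has order at most $N$, and
\[
x(s)^*\mu=\kappa\,(\|\fb\|/|\fb|)^\theta\quad\text{on }\RZ{A_v}.
\]
Then $x_0^*\colon H^i(\RZ P,\cO(\mu))\to H^i(\RZ S,\cO(\mu))$ factors through $H^i(\RZ S,\cO(\kappa))$.
\end{proposition}
\begin{proof}
On each model of $S$, take the relative spectrum of the direct image of $\bigoplus_{j\ge0}\cO(r^{-j})s^j$. It maps to $\A^n_R$ by $x(s)$. Let $T$ be the inverse limit of the preimages of $P$. There is a zero section $o\colon\RZ S\to T$, and the local ring of $T$ at $o(v)$ is $A_v$.

Let $q\colon U\to T$ be the space of valuations of $K(S)(s)$ centered on $T$, and put $\mathcal F=\cO(x(s)^*\mu)$. Composition with the $s$-adic valuation gives a lift $\iota\colon\RZ S\to U$ of $o$. The map $x_0^*$ is the composite
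\[
H^i(\RZ P,\cO(\mu))\to H^i(U,\mathcal F)\to H^i(\RZ S,o^{-1}Rq_*\mathcal F)\to H^i(\RZ S,\cO(\mu)),
\]
where the last arrow is restriction along $\iota$ followed by evaluation at $s=0$. The stalk of $o^{-1}Rq_*\mathcal F$ at $v$ is $R\Gamma(\RZ{A_v},\mathcal F)$. By Lemma~\ref{lem:disc}, this complex is a sheaf in degree zero, and evaluation maps it into $\cO(\kappa)$.
\end{proof}

\subsection{A projective family of jets}\label{sec:family}
Let $X\subset P$ be a complete intersection with $d\ge1$, and let $g\ne0$ be a polynomial over $R$. Give the $n$ coordinates of $x_j$ degree $j$, and expand
\[
f_a(x_0+x_1s+\dots+x_es^e)=\sum_jf_{a,j}s^j,\qquad g(x_0+x_1s+\dots+x_es^e)=\sum_jg_js^j .
\]
Then $f_{a,j}$ and $g_j$ are homogeneous of degree $j$ in $\cO(P)[x_1,\dots,x_e]$.

\begin{lemma}\label{lem:pole}
Let $\Lambda$ be $k$ or $K$, and assume that $(X_\Lambda,g)$ satisfies \textnormal{(J)}. For $e\gg0$ and $N=\lfloor e/2\rfloor$, there are homogeneous $h_1,\dots,h_b\in R[x_1,\dots,x_e]$ of positive degree with the following properties.
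\begin{enumerate}
\item Every jet in $J_eX_\Lambda$ on which $h_1,\dots,h_b$ and $g_0,\dots,g_N$ vanish is constant.
\item For a field $L\supseteq K(P)$, let $C_L$ be the quotient of $L[x_1,\dots,x_e]$ by the $h_i$ and by the $f_{a,j}$ with $1\le j\le e$. Then $\Proj C_L$ carries a coherent sheaf whose Euler characteristic is prime to $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\varepsilon\le1$ in (J). Let $\mathcal N_0$ be the $\Proj$ of the cone $\{g_0=\dots=g_N=0\}\subseteq J_eX_\Lambda$. Let $\mathcal N_u\subseteq\mathcal N_0$ consist of the jets which are polynomials in $s^{p^u}$. It is empty if $p^u>e$. Put $d_u=\dim\mathcal N_u+1$, with $d_u=0$ if $\mathcal N_u$ is empty.

After replacing $s^{p^u}$ by $s$, the jets in $\mathcal N_u$ become $\lfloor e/p^u\rfloor$-jets with $\ord g\ge\lfloor N/p^u\rfloor+1$. So (J) gives
\begin{equation}\label{eq:du}
d_u\le d\lfloor e/p^u\rfloor+d-\varepsilon N/p^u .
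\end{equation}

We choose the $h_i$ by descending induction on $u$. At stage $u$ we add $d_u-d_{u+1}$ forms of degree $p^uw$, where $w$ is the prime-to-$p$ part of $e!$. Suppose that the zero locus $Z\subseteq\mathcal N_0$ of the forms already chosen misses $\mathcal N_{u+1}$. If $p^{u+1}\nmid j$, then each coordinate of $x_j$ has a power of degree $p^uw$. So the forms of this degree have no common zero on $Z$. Since $\Lambda$ is infinite, a general one lowers the dimension of every nonempty $Z\cap\mathcal N_{u'}$. At the end of stage $u$ we have chosen $d_u$ forms in total, so their zero locus misses $\mathcal N_u$. Stage $0$ gives (a). Finally, lift the coefficients to $R$ or clear denominators.

The Koszul complex of the equations defining $C_L$ has Hilbert series
\[
\Phi(T)=\frac{\prod_i(1-T^{\deg h_i})}{\prod_{j=1}^e(1-T^j)^d} .
\]
Modulo $p$, the order of vanishing of $1-T^j$ at $T=1$ is the largest power of $p$ dividing $j$. This equals $\sum_{p^u\mid j}\varphi(p^u)$, where $\varphi$ is Euler's function. Exactly $d_u$ of the degrees $\deg h_i$ are divisible by $p^u$. So the order of the pole of $\Phi\bmod p$ at $T=1$ is
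\[
\sum_{p^u\le e}\varphi(p^u)\bigl(d\lfloor e/p^u\rfloor-d_u\bigr)\ \ge\ \sum_{p^u\le e}\varphi(p^u)\Bigl(\frac{\varepsilon N}{p^u}-d\Bigr)\ \ge\ \frac{\varepsilon N}{2}\log_pe-de ,
\]
by \eqref{eq:du}. This is positive for $e\gg0$. Hence $\Phi\bmod p$ is not a polynomial, and infinitely many coefficients of $\Phi$ are prime to $p$.

The Koszul homology modules $M_i$ are finitely generated graded $C_L$-modules. For $m\gg0$, the coefficient of $T^m$ in $\Phi$ is $\sum_i(-1)^i\chi(\Proj C_L,\widetilde{M_i(m)})$. This gives (b).
\end{proof}

\subsection{Improving bounds}
Keep the notation of \S\ref{sec:family}. We treat two cases at once.
\begin{itemize}
\item \emph{Special case:} $(X_k,g)$ satisfies (J). We put $\delta=1$, and allow $P$ to be shrunk around a given point of $P_k$.
\item \emph{Generic case:} $(X_K,g)$ satisfies (J). We put $\delta=\varpi$.
\end{itemize}
Fix $\ell\in\{2,3\}$ different from $p$. For an integer $M>0$, define
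\[
\beta=\min(1,|I|/|g|),\qquad\beta_0=\min(1,|I|/|\delta|^M).
\]

\begin{proposition}\label{prop:flow}
There are $M$ and $\sigma_0>0$ such that, for all $\tau,\sigma\in\Z_{(p)}$ with $0<\sigma\le\sigma_0$ and all $i$, the map
\[
H^i\bigl(\RZ P,\cO(|I|^{-\tau}\min(\beta,\beta_0^{1/\ell})^\sigma)\bigr)\longrightarrow H^i\bigl(\RZ P,\cO(|I|^{-\tau}\beta^\sigma)\bigr)
\]
is surjective.
\end{proposition}
\begin{proof}
Take $e$, $N$ and the $h_i$ from Lemma~\ref{lem:pole}. Let $\mathfrak n\subseteq\cO(P)[x_1,\dots,x_e]$ be generated by $I$, the $h_i$, the $f_{a,j}$ with $1\le j\le e$, and $g_0,\dots,g_N$. The $\Proj$ of the quotient is proper over $P$ and has empty fiber over $\Lambda$. In the special case, shrink $P$ to make it empty. In both cases there is then $M'>0$ such that
\begin{equation}\label{eq:null}
(\delta y)^{M'}\in\mathfrak n\quad\text{for every coordinate $y$ of }x_1,\dots,x_e .
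\end{equation}
Put $M=2M'$, and choose $\sigma_0>0$ with $\sigma_0\,e\deg g<1$.

The two weights in the statement are tame. If $p\nmid m$, a polynomial $T^m-h$ has an irreducible factor of degree prime to $p$. So there is a finite cover $P_1\to P$ of degree prime to $p$ on which both weights are locally of the form $|h|$. Put $L=K(P_1)$.

By Lemma~\ref{lem:pole}(b) and d\'evissage, some integral closed subscheme $S_L\subseteq\Proj C_L$ has $\chi(\cO_{S_L})$ prime to $p$. Choose one of minimal dimension. Sheaves with smaller support then have Euler characteristic divisible by $p$. So $\chi(\cO_T)\equiv\chi(\cO_{S_L})\pmod p$ for every model $T$ of $S_L$. Extend $S_L$ to an integral scheme $S$ projective over $P_1$. By Lemma~\ref{lem:trace}(a) and (b), it suffices to lift each class after pulling it back to $\RZ S$.

The homogeneous localization of the coordinate ring of $S_L$ is a Laurent polynomial ring over $K(S)$. Setting its variable equal to $1$ gives a nonzero point $(x_1,\dots,x_e)$ of $\Spec C_L$ with values in $K(S)$. Define weights on $S$ by
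\[
\lambda=\max_{j\ge1}|x_j|^{1/j},\qquad r=|I|^{1/(e+1)}/\lambda .
\]
Then $x(s)$ is a family of discs of radius $r$.

We have $f_{a,j}=0$ for $1\le j\le e$, and $|f_{a,j}|\le\lambda^j$ for all $j$. So $|f_a(x(s))-f_a(x_0)|<|I|$ wherever $|s|<r$. Hence $x(s)^*|I|=|I|$ on every $\RZ{A_v}$. Put
\[
\fb=\{f_1(x_0),\dots,f_c(x_0),\,g(x(s))\}.
\]
This set has order at most $e\deg g$, and $x(s)^*\beta=|I|/|\fb|$. Proposition~\ref{prop:transport} applies with $\theta=\sigma$ and $\kappa=|I|^{-\tau}(|I|/\|\fb\|)^\sigma$. Since $|I|/\|\fb\|\le\beta\le1$, it remains to show that $|I|/\|\fb\|\le\beta_0^{1/2}$.

Fix $v\in\RZ S$. Over an extension of the valued field, rescale $s$ so that $\lambda=1$. Then all coordinates of $x_1,\dots,x_e$ are integral, and one is a unit. Evaluating \eqref{eq:null} and undoing the rescaling gives
\[
|\delta|^{M'}\le\max\bigl(|I|,\ \max_{j\le N}|g_j|\lambda^{-j}\bigr).
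\]
If $|I|\ge|\delta|^{M'}$, then $\beta_0=1$ and we are done. Otherwise
\[
\|\fb\|\ge\max_{j\le N}|g_j|r^j\ge|\delta|^{M'}|I|^{N/(e+1)}\ge|\delta|^{M/2}|I|^{1/2},
\]
which is the required bound.
\end{proof}

\begin{corollary}\label{cor:extend}
Let $X'\subseteq X$ be an integral closed subscheme on which $g\delta\ne0$. For every $\gamma\in H^i(\RZ P,\cO/\cO(\beta))$ there is a class in $H^i(\RZ P,\cO/\fr(\beta_0))$ with the same restriction to $H^i(\RZ{X'},\cO)$.
\end{corollary}
\begin{proof}
Put $\mathcal J=\cO(\min(\beta,\beta_0^{1/\ell})^\sigma)$, with $\sigma\le1$ as in Proposition~\ref{prop:flow}. Then $H^{i+1}(\mathcal J)\to H^{i+1}(\cO(\beta^\sigma))$ is surjective. Comparing long exact sequences shows that $H^i(\cO/\mathcal J)\to H^i(\cO/\cO(\beta^\sigma))$ is surjective. Lift the image of $\gamma$ and map the lift to $H^i(\cO/\fr(\beta_0))$. The restriction to $\RZ{X'}$ is unchanged, since it kills all these ideals.
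\end{proof}

\section{Du Bois singularities and Kov\'acs vanishing}
Call a closed subset $Z\subsetneq P$ \emph{acyclic} if $H^i(\RZ P,\fr_Z)=0$ along $P_k$ for all $i>0$. By \eqref{eq:lattice},
\begin{equation}\label{eq:MV}
\text{if $Z$, $Z'$ and $Z\cup Z'$ are acyclic, then so is $Z\cap Z'$.}
\end{equation}

\subsection{Hypersurfaces}
\begin{proposition}\label{prop:hyp}
Let $V(f)\subset P$ be a hypersurface whose special fiber satisfies \textnormal{(L)}. Let $m\ge2$ be prime to $p$. Then $H^i(\RZ P,\cO(|f|^{1/m}))=0$ along $P_k$ for all $i>0$.
\end{proposition}
\begin{proof}
Fix a closed point $x\in P_k$ and $i>0$. By Corollary~\ref{cor:affine} we may assume $f(x)=0$. Put $F=z^m-f$ and $g=z^{2m-2}$. Let $Q$ be a sufficiently small affine neighborhood of $(x,0)$ in $P\times\A^1$.

\emph{Step 1: the pair $(V(F)_k,g)$ satisfies \textnormal{(J)}.} Consider the $e$-jets of $V(F)_k$ with $\ord z=j$, where $0\le j\le e+1$. We show that they form a set of dimension at most $(e+1)n-j$.

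If $mj>e$, the jet in $P_k$ lies in $J_eV(f)_k$. So the dimension is at most $(e+1)(n-1)+(e+1-j)$. If $mj\le e$, the jet in $P_k$ has $\ord f=mj$. By (L) it varies in a set of dimension at most $(e+1)n-mj$. It determines $z$ modulo $s^{e+1-(m-1)j}$ up to finitely many choices, because $p\nmid m$. This gives the bound in both cases, so (J) holds for $z$ and hence for $g$.

\emph{Step 2: $H^i(\RZ Q,\cO(|F|^{-\tau}))=0$ for $\tau\in\Z_{(p)}\cap(0,1)$.} We use the discs $z\mapsto z+s$ over $S=Q$, with $\fb$ consisting of
\[
(z+s)^m-f=F+mz^{m-1}s+\dots+s^m .
\]
First take the radius $r=1$. Then $\|\fb\|=1$ and $\fb$ has order at most $m$. For $\tau<1/m$, Proposition~\ref{prop:transport} shows that every class comes from $H^i(\RZ Q,\cO)=0$.

Now let $\tau\ge1/m$, and take $r=|F|^{1/2}$. Then $\fb$ has order at most one, and
\[
\|\fb\|=\max(|F|,|z|^{m-1}|F|^{1/2})=|F|\beta^{-1/2},\qquad\text{where }\beta=\min(1,|F|/|g|).
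\]
Since $\tau<1$, Proposition~\ref{prop:transport} shows that every class comes from $\cO(|F|^{-\tau}\beta^{\tau/2})$.

By Step 1 we may apply the special case of Proposition~\ref{prop:flow}, in which $\beta_0=|F|$. Fix $\sigma\in\Z_{(p)}$ with $0<\sigma\le\min(\sigma_0,1/(2m))$. Every class comes from $\cO(|F|^{-\tau}\beta^\sigma)$, and therefore from $\cO(|F|^{-\tau+\sigma/\ell})$. The gain $\sigma/\ell$ does not depend on $\tau$. So finitely many repetitions bring $\tau$ into $(0,1/m)$.

\emph{Step 3.} The sheaf $\fr(|F|)$ is the union of the sheaves $F\cdot\cO(|F|^{-\tau})$ with $\tau<1$. By Step 2 and Corollary~\ref{cor:affine},
\begin{equation}\label{eq:F}
H^i(\RZ Q,\cO/\fr(|F|))=0 .
\end{equation}
Let $\alpha\in H^i(\RZ P,\cO(|f|^{1/m}))$. The sheaf $\cO/\cO(\beta)$ on $\RZ Q$ is supported on the closed set $\{|F|<|g|\}$. On this set $|f|=|z|^m$. So pullback followed by division by $z$ gives a class $\alpha/z\in H^i(\RZ Q,\cO/\cO(\beta))$.

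Let $X'$ be a component of $V(F)\subset P\times\A^1$ whose degree over $P$ is prime to $p$. Its only point over $x$ is $(x,0)$. By Corollary~\ref{cor:extend} and \eqref{eq:F}, the restriction of $\alpha/z$ to $H^i(\RZ{X'},\cO)$ vanishes at this point. On $\RZ{X'}$ we have $\cO(|f|^{1/m})=z\cO$. So the pullback of $\alpha$ vanishes there, and $\alpha$ vanishes at $x$ by Lemma~\ref{lem:trace}(a).
\end{proof}

\subsection{Complete intersections}
\begin{theorem}\label{thm:acyclic}
Let $X\subset P$ be a complete intersection such that $X_k$ satisfies \textnormal{(L)}. Then $X$ is acyclic. If $R\ne k$, then $P_k$, $X\cup P_k$ and $X_k$ are acyclic as well.
\end{theorem}
\begin{proof}
Suppose first that $X=V(f)$. Then $\fr_X$ is the union of the sheaves $\cO(|f|^{1/m})$, so Proposition~\ref{prop:hyp} applies. Similarly, $\fr_{X\cup P_k}$ is the union of the $\cO(|\varpi f|^{1/m})$. Over $R[\varpi^{1/m}]$ this sheaf becomes isomorphic to $\cO(|f|^{1/m})$, and the special fiber does not change. So it has no higher cohomology along $P_k$, by Proposition~\ref{prop:hyp} and Lemma~\ref{lem:trace}(a). The same argument with $f=1$ treats $P_k$.

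In general, put $\widetilde P=P\times\mathrm{GL}_c$ and $\widetilde f_a=\sum_bu_{ab}f_b$, where $(u_{ab})$ is the universal matrix. For a nonempty $\Sigma\subseteq\{1,\dots,c\}$, let $H_\Sigma$ be the hypersurface defined by $\prod_{a\in\Sigma}\widetilde f_a$. We claim that its special fiber satisfies (L).

It suffices to show that the $e$-jets of $\widetilde P_k$ with $\ord\widetilde f_a\ge l_a$ for $a\in\Sigma$ have codimension at least $\sum l_a$, whenever $l_a\le e+1$. The jets of $P_k$ with $\ord I=j$ have codimension at least $cj$, by (L). Over each of them, the condition on the $a$-th row of $u$ is linear of codimension $\max(l_a-j,0)$. Since $cj+\sum_a\max(l_a-j,0)\ge\sum_al_a$, the claim follows.

So every $H_\Sigma$ is acyclic. Consider the Mayer--Vietoris complex
\[
0\to\fr_{H_{\{1,\dots,c\}}}\to\dots\to\bigoplus_{|\Sigma|=2}\fr_{H_\Sigma}\to\bigoplus_{|\Sigma|=1}\fr_{H_\Sigma}\to\fr_{X\times\mathrm{GL}_c}\to0 .
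\]
It is exact by \eqref{eq:lattice}, because at each stalk one of the ideals $\fr_{H_{\{a\}}}$ contains all the others. Hence $X\times\mathrm{GL}_c$ is acyclic. Restriction along the identity section is a retraction of the pullback from $\RZ P$, so $X$ is acyclic. Replacing each $H_\Sigma$ by $H_\Sigma\cup\widetilde P_k$ treats $X\cup P_k$. Finally, $X_k$ is acyclic by \eqref{eq:MV}.
\end{proof}

\begin{theorem}\label{thm:almost}
Let $X\subset P$ be an integral complete intersection, and let $i>0$.
\begin{enumerate}
\item If $R=k$, and $X$ is klt and has a resolution, then $H^i(\RZ X,\cO)=0$.
\item If $R\ne k$, $X_k$ is slc and $X_K$ is klt, then $\varpi H^i(\RZ X,\cO)=0$ along $P_k$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume $d\ge1$. Let $\alpha\in H^i(\RZ X,\cO)$. It comes from the strict transform $X_1$ of $X$ in the blow-up $P_1$ of an ideal $\mathfrak c\subseteq\cO(P)$ which is nonzero on $X$. Choose a polynomial $g\in\mathfrak c$ which is nonzero on $X$. The ideal $J$ of $X_1$ agrees with $I$ where $g\ne0$. After replacing $g$ by a power, we have $gJ\subseteq I\cO_{P_1}$, and so $|J|\le\beta$. Thus $\alpha$ is the restriction of a class in $H^i(\RZ P,\cO/\cO(\beta))$.

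By Proposition~\ref{prop:jets}, the fiber $X_k$ satisfies (L). Moreover, (J) holds on $X_k$ in case (a), and on $X_K$ in case (b), where resolutions exist since $K$ has characteristic zero. By Corollary~\ref{cor:extend}, locally along $P_k$ the class $\alpha$ is the restriction of some $\gamma_0\in H^i(\RZ P,\cO/\fr(\beta_0))$.

In case (a) we have $\fr(\beta_0)=\fr_X$. So $\gamma_0=0$ by Theorem~\ref{thm:acyclic} and Corollary~\ref{cor:affine}.

In case (b) we have $\beta_0\le|I|/|\varpi|^M$, and hence $\varpi\,\fr(\beta_0)\subseteq\fr_{X\cup P_k}$. Multiplication by $\varpi$ therefore gives a map
\[
\cO/\fr(\beta_0)\longrightarrow\fr_{P_k}/\fr_{X\cup P_k}.
\]
The target has no higher cohomology along $P_k$, by Theorem~\ref{thm:acyclic}. The image of $\gamma_0$ restricts to $\varpi\alpha$, so $\varpi\alpha=0$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}
We return to the ring $R$ of the introduction. The hypotheses of Theorems~\ref{thm:main} and~\ref{thm:DB} are preserved by passing to the strict henselization of $R$ and taking connected components. The conclusions descend by flat base change. So we may still assume that $k$ is algebraically closed.

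For $m$ prime to $p$, put $R_m=R[t]/(t^m-\varpi)$ and $X_m=X\otimes_RR_m$. If $X$ is a locally stable lci with $X_k\neq\emptyset$, then $X_m$ is an lci with normal generic fiber and reduced special fiber $X_k$. So it is normal, and it is integral by Eisenstein's criterion. Thus $X_m$ is a locally stable lci over $R_m$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Over $X_K$ the theorem holds by \cite{Elk}. So we work at a closed point of $X_k$, and assume that $X\subset P$ is a complete intersection. Let $\alpha\in H^i(Y,\cO_Y)$ with $i>0$. Choose $m$ prime to $p$ and larger than all multiplicities of $\operatorname{div}_Y\varpi$.

By Theorem~\ref{thm:almost}(b) over $R_m$, we have $t\alpha=0$ in $H^i(\RZ{X_m},\cO)$. Equivalently, $\alpha$ vanishes in $H^i(\RZ{X_m},\cO(|\varpi|^{-1/m}))$. By Lemma~\ref{lem:trace}(a) it vanishes in $H^i(\RZ X,\cO(|\varpi|^{-1/m}))$. Since $\RZ X=\RZ Y$, Lemma~\ref{lem:trace}(c) gives $\alpha=0$. As $X$ is normal, we obtain $R\pi_*\cO_Y\simeq\cO_X$. Both schemes are Gorenstein, so Grothendieck duality gives $R\pi_*\omega_Y\simeq\omega_X$.

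Now let $(X,X_k)$ be plt. Then $B_\pi$ is the strict transform of $X_k$, and it is regular. The scheme $X_k$ is regular in codimension one and Cohen--Macaulay, so it is normal. It is klt by adjunction. Theorem~\ref{thm:almost}(a) and Lemma~\ref{lem:trace}(c) give $R\pi_*\cO_{B_\pi}\simeq\cO_{X_k}$. Pushing forward
\[
0\longrightarrow\cO_Y(-B_\pi)\longrightarrow\cO_Y\longrightarrow\cO_{B_\pi}\longrightarrow0
\]
yields $R\pi_*\cO_Y(-B_\pi)\simeq\cO_X(-X_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DB}]
We work at a closed point of $X_k$, with $X\subset P$ a complete intersection. It is acyclic by Proposition~\ref{prop:jets} and Theorem~\ref{thm:acyclic}.

(a) By Corollary~\ref{cor:affine} and Lemma~\ref{lem:trace}(c), we have $R\rho_*\cO_{\widetilde P}\simeq\cO_P$. By \eqref{eq:snc}, $R\rho_*\cO_{\widetilde P}(-D)$ is the ideal sheaf of $X$. The claim follows.

(b) First we check that $Z$ is acyclic. In case (ii) this is Theorem~\ref{thm:acyclic}. In case (i), lift local equations of $Z$ in $P_k$. Then $Z$ is the special fiber of a complete intersection in $P$, and the same theorem applies. In case (iii), write $Z=X_k\cup W=X\cap(W\cup P_k)$. The sets $X$ and $W\cup P_k$ and their union $X\cup P_k$ are acyclic, so \eqref{eq:MV} applies. Hence
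\begin{equation}\label{eq:quotient}
H^i(\RZ P,\fr_Z/\fr_X)=0\quad\text{for }i>0 .
\end{equation}

By \cite{RG}, there is a blow-up $P_1\to P$ with center in $Z$ such that the strict transform $X_1$ dominates $Y$. Let $Z_1\subset P_1$ be the preimage of $Z$, so that $X_1\cup Z_1$ is the preimage of $X$. A class $\alpha\in H^i(Y,\cO_Y(-E))$ pulls back to the ideal of $(X_1\cap Z_1)_{\rm red}$ in $X_1$. On $\RZ P$, this ideal maps to
\[
\fr_{X_1\cap Z_1}/\fr_{X_1}\simeq\fr_{Z_1}/\fr_{X_1\cup Z_1}=\fr_Z/\fr_X ,
\]
by \eqref{eq:lattice}. Restricting to $\RZ X$ recovers the image of $\alpha$ in $H^i(\RZ Y,\fr_E)$. For $i>0$ this image is zero by \eqref{eq:quotient}. So $\alpha=0$ by \eqref{eq:snc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
We have $\RZ X=\RZ Y$, since both schemes are proper over $R$. Choose $m>i$ prime to $p$ such that $(Y,\frac im\operatorname{div}\varpi)$ is klt, and put $\mu=|\varpi|^{-i/m}$. Lemma~\ref{lem:trace}(c) gives an $R$-linear map
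\[
H^i(X,\cO_X)\longrightarrow H^i(\RZ X,\cO(\mu))\longrightarrow H^i(Y,\cO_Y).
\]
We show that it is surjective. Let $\alpha\in H^i(Y,\cO_Y)$.

By Theorem~\ref{thm:almost}(b) and properness, $t$ kills the higher direct images of $\cO$ under $\RZ{X_m}\to X_m$. By the Leray spectral sequence, $t^i\alpha$ comes from
\[
H^i(X_m,\cO_{X_m})=\bigoplus_{a=0}^{m-1}t^aH^i(X,\cO_X).
\]
So $\alpha=\sum_at^{a-i}\alpha_a$ in $H^i(\RZ{X_m},\cO(\mu))$, with $\alpha_a\in H^i(X,\cO_X)$. The trace of $t^{a-i}$ is zero unless $a=i$. Applying the retraction of Lemma~\ref{lem:trace}(a) gives $\alpha=\alpha_i$ in $H^i(\RZ X,\cO(\mu))$. Hence $\alpha_i$ maps to $\alpha$.
\end{proof}

\section{A counterexample}\label{sec:example}
Totaro's threefold shows that the hypotheses on the two fibers do not suffice without the lci condition.

\begin{proposition}[cf.\ \cite{Tot}]
There is a normal scheme $X$, flat and of finite type over $\Z_2$, whose special fiber is terminal and whose generic fiber is klt, but which is not Cohen--Macaulay. In particular, no resolution of $X$ satisfies both isomorphisms of Theorem~\ref{thm:main}.
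\end{proposition}
\begin{proof}
Let $X$ be the quotient of $\mathbb G_m^3$ over $\Z_2$ by the inversion map. The ring of invariants has a basis consisting of the orbit sums of monomials. So its formation commutes with base change. The generic fiber has quotient singularities in characteristic zero, hence is klt. The special fiber is terminal and not Cohen--Macaulay by \cite[Theorem 5.1]{Tot}. Therefore $X$ is not Cohen--Macaulay. By duality, the two isomorphisms of Theorem~\ref{thm:main} together would imply that it is.
\end{proof}

\end{document}
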